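\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{mathtools,amssymb,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem*{conjS}{Conjecture S}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\length}{length}
\newcommand{\HH}{\mathrm H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fq}{\mathbb F_q}
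\newcommand{\OO}{\mathcal O}
\newcommand{\SL}{\mathrm{SL}}
\title{Prescribing the cohomology of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Cruz and Marczinzik showed that $|G/G'|$ divides $|\HH^{2m}(G,\Z)|$ for every finite group $G$. We prove that this is the only restriction: subject to it, $G/G'$ and the groups $\HH^i(G,\Z)$ with $4\leq i\leq n$ can be prescribed arbitrarily. The main tool is a Kan--Thurston theorem for finite groups. It also gives, for every $n$, nontrivial finite groups whose integral homology vanishes in degrees $1,\ldots,n$. We extend the divisibility to lattices with absolutely simple reduction. This proves the conjecture of Erdmann, Kl\'asz and Marczinzik on selfextensions for simple modules with two different lifts. We show that the general conjecture is false over every field of positive characteristic.
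\end{abstract}
\maketitle

\section*{Introduction}
A basic problem in the cohomology of groups is to decide which sequences of abelian groups can occur. For infinite groups there is no restriction, because by a theorem of Kan and Thurston \cite{KT} every connected space has the homology of a group. See \cite{BDH,BDM} for versions with finiteness conditions.

Finite groups are more rigid. If $G$ is finite, then $\HH^i(G,\Z)\cong\HH_{i-1}(G,\Z)$ is finite for $i\geq2$, and for $G\neq1$ infinitely many of these groups are nonzero \cite{Swa}. Kuo proved that a nontrivial $p$-group has nonzero integral cohomology in each even degree; see \cite{Ade1}, where this is extended to lattices. Recently Cruz and Marczinzik \cite[Theorem~1]{CM} found a restriction that applies to all finite groups:
\begin{equation}\label{eq:CM}
 |G/G'|\ \text{ divides }\ |\HH^{2m}(G,\Z)|\qquad(m\geq1).\tag{$*$}
\end{equation}
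Our main result turns \eqref{eq:CM} into a necessary and sufficient condition.

\begin{thmintro}\label{thm:main}
Let $n\geq4$ and let $Q,A_3,\ldots,A_n$ be finite abelian groups. The following are equivalent.
\begin{enumerate}
\item There is a finite group $G$ with $G/G'\cong Q$ and $\HH^i(G,\Z)\cong A_i$ for $4\leq i\leq n$.
\item $|Q|$ divides $|A_i|$ for every even $i$ with $4\leq i\leq n$.
\end{enumerate}
When they hold, $G$ can be chosen so that also $\HH^3(G,\Z)\cong\Lambda^2Q\oplus A_3$.
\end{thmintro}

Thus the bound \eqref{eq:CM} is attained for every abelianization, simultaneously in all even degrees up to $n$. For $m\geq2$ the group $\HH^{2m}(G,\Z)$ can be cyclic however large the rank of $G/G'$ is. When $G/G'$ is cyclic, the theorem lists all possible initial segments of the integral cohomology groups.

The case $Q=1$ bears on the question whether the vanishing of some fixed number of initial homology groups forces a finite group to be trivial; see \cite{Ade2,Mil}. The best earlier example that we know is the Mathieu group $M_{23}$. Its integral homology vanishes in degrees $1$ to $4$ by work of Milgram \cite{Mil}, and it is nonzero in degree $5$ (see also \cite{DE}). The answer to the question is negative.

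\begin{corintro}\label{cor:acyclic}
For every $n\geq1$, every finite perfect group is a quotient of a finite group $G$ with $\HH_i(G,\Z)=0$ for $1\leq i\leq n$.
\end{corintro}

Both results rest on the following finite form of the Kan--Thurston theorem. We call a space \emph{$\pi$-finite} if it is connected, its homotopy groups are finite, and only finitely many of them are nonzero.

\begin{thmintro}\label{thm:KT}
Let $X$ be a $\pi$-finite space and let $n\geq1$. There are a finite group $G$ and a map $BG\to X$ whose homotopy fibre $F$ satisfies $\widetilde\HH_i(F,\Z)=0$ for $i\leq n$. In particular, $G\to\pi_1X$ is surjective, and the map induces isomorphisms in homology and cohomology in degrees at most $n$, with any local coefficients on $X$.
\end{thmintro}

The proof uses groups of block triangular matrices over finite fields to move the homotopy groups of $X$ down, one degree at a time. It draws on three older ideas: Berrick's infinite acyclic triangular groups with prescribed centre \cite{Ber}, Quillen's use of diagonal matrices to kill cohomology in the defining characteristic \cite{Qui}, and Betley's vanishing theorem for the homology of stable linear groups with polynomial coefficients \cite{Bet}. We prove the finite statement that we need directly.

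We next consider nontrivial coefficients. The motivation for \eqref{eq:CM} was the following conjecture of Erdmann, Kl\'asz and Marczinzik \cite{EKM}.

\begin{conjS}
If $G$ is a finite group, $K$ is a field and $S$ is a simple $KG$-module with $\Ext^1_{KG}(S,S)\neq0$, then $\Ext^i_{KG}(S,S)\neq0$ for all $i\geq1$.
\end{conjS}

It is proved in \cite{EKM} for tame blocks and for groups with a normal $p$-complement. In \cite{CM} it is proved for the trivial module, and the general case is recorded as open.

Let $\OO$ be the valuation ring of a finite extension of $\Q_p$, with maximal ideal $\mathfrak m$ and residue field $k$. A \emph{lift} of a $kG$-module $S$ is an $\OO G$-lattice $L$ with $L/\mathfrak mL\cong S$. If $L$ has character $\chi$, we define its congruence ideal by
\[
 \eta(L)=\{\chi(x): x\in\OO G,\ \psi(x)=0\text{ for every character }\psi\neq\chi\text{ of a lift of }S\}.
\]

\begin{thmintro}\label{thm:lattice}
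Let $L$ be a lift of an absolutely simple $kG$-module $S$. Then
\[
 \length_\OO\Ext^{2m}_{\OO G}(L,L)\ \geq\ \length_\OO\OO/\eta(L)\qquad(m\geq1).
\]
If $S$ has two lifts with different characters, then $\Ext^i_{kG}(S,S)\neq0$ for all $i\geq1$.
\end{thmintro}

The case of the trivial module is \eqref{eq:CM}, and our proof adapts the argument with minors from \cite{CM}. The inequality is an analogue of the one between cotangent space and congruence module in the Wiles--Lenstra criterion \cite{Len}. Without a further hypothesis, Conjecture~S holds in degree two and in no higher degree.

\begin{thmintro}\label{thm:S}
\begin{enumerate}
\item If $S$ is a simple $KG$-module with $\Ext^1_{KG}(S,S)\neq0$, then $\Ext^2_{KG}(S,S)\neq0$.
\item For every prime $p$ and every $n\geq3$ there is a finite group $G$ such that, over every field $K$ of characteristic $p$, some simple $KG$-module $S$ satisfies
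\[
 \Ext^1_{KG}(S,S)\neq0,\qquad \Ext^i_{KG}(S,S)=0\quad(3\leq i\leq n).
\]
\end{enumerate}
\end{thmintro}

Part (1) is elementary, and we include it to show that (2) is sharp. Section~1 collects the facts on fibrations and polynomial functors that we use, and Section~2 contains the proofs.

\section{Preliminaries}
Modules are left modules. Spaces have the homotopy type of CW complexes, and fibres and pullbacks are taken in the homotopy sense. We write $\widetilde Y$ for the universal cover of $Y$. Throughout, $n\geq1$ is a fixed integer and $p$ denotes a prime.

We use the following standard facts from Serre's theory \cite{Ser}. A $\pi$-finite space has a CW model with finite skeleta. Its homology groups in positive degrees are finite and involve only primes that divide the order of some homotopy group. A simply connected space with finite reduced homology groups has finite homotopy groups.

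\begin{definition}
Let $R$ be $\Z$ or $\Fp$. A space $F$ is \emph{$(n,R)$-acyclic} if it is connected and $\HH_i(F,R)=0$ for $1\leq i\leq n$. A map of connected spaces is \emph{$(n,R)$-acyclic} if its fibre is.
\end{definition}

\begin{lemma}\label{lem:acyclic}
The $(n,R)$-acyclic maps are closed under pullback and composition. They are surjective on $\pi_1$. They induce isomorphisms on $\HH_i$ and $\HH^i$ for $i\leq n$, with coefficients in any local system of $R$-modules on the target.
\end{lemma}
\begin{proof}
Pullback preserves fibres, and a connected fibre gives surjectivity on $\pi_1$. The rows $1,\ldots,n$ of the Serre spectral sequence vanish, which gives the isomorphisms. For a composite $f\circ g$, apply this to the map from the fibre of $f\circ g$ to the fibre of $f$, which is a pullback of $g$.
\end{proof}

For a $G$-module $M$ and $r\geq1$, let $K_G(M,r)=EG\times_GK(M,r)$. This space fibres over $BG$ and has a zero section. If $Y$ is a space over $BG$, then a class $c\in\HH^r(Y,M)$ is represented by a map $Y\to K_G(M,r)$ over $BG$; see \cite[Chapter~VI]{GJ}. For $r\geq2$ we write $Y[c]$ for the pullback of the zero section along this map. The fibre of $Y[c]\to Y$ is $K(M,r-1)$, and its fundamental class transgresses to $\pm c$. The construction commutes with pullback, and for the zero class on $BG$ it gives $K_G(M,r-1)$.

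\begin{definition}
Let $G$ be a finite group. A \emph{$p$-tower} over $BG$ is a sequence of fibrations
\[
 Y=Y_l\longrightarrow\cdots\longrightarrow Y_1\longrightarrow Y_0=BG
\]
with fibres $K(M_i,r_i)$, where each $M_i$ is a finite elementary abelian $p$-group and $r_i\geq1$. Its \emph{weight} is $\sum_i(r_i-1)$.
\end{definition}

Suppose that $Y$ is $\pi$-finite, that $\pi_rY$ is a $p$-group for all $r\geq2$, and that $\pi_1Y\to G$ is a surjection whose kernel is a $p$-group. Then $Y\to BG$ factors as a $p$-tower. To see this, refine the Postnikov tower of $Y$ by the Frattini series of the kernel and by the submodules $p^j\pi_rY$.

\begin{lemma}\label{lem:plus}
Let $H$ be a finite perfect group and let $R$ be $\Z$ or $\Fp$. There are a $\pi$-finite $(n,R)$-acyclic space $A$ and a map $A\to BH$ that is surjective on $\pi_1$. For $R=\Fp$ this map can be taken to be a $p$-tower.
\end{lemma}
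\begin{proof}
Let $B$ be Quillen's plus construction $BH^+$, localised at $p$ if $R=\Fp$. It is simply connected and has finite homotopy groups, which are $p$-groups if $R=\Fp$. The map $BH\to B$ is an $R$-homology isomorphism with simply connected target, so its fibre has the $R$-homology of a point. Let $B'$ be the $(n+1)$st Postnikov section of $B$. Then $BH\to B'$ is $(n,R)$-acyclic by Lemma~\ref{lem:acyclic}, and we let $A$ be its fibre. The fibre of $A\to BH$ is the connected space $\Omega B'$, which gives the remaining assertions.
\end{proof}

Now let $q=p^f$. By a \emph{functor} we mean a functor $\Phi$ from finite-dimensional $\Fq$-vector spaces to $\Fp$-vector spaces, not assumed to be additive.

\begin{definition}
A functor $\Phi$ is \emph{reduced} if $\Phi(0)=0$. It has \emph{degree at most $d$} if, for all $W$ and $W'$, the linear map
\[
 \Fp[\Hom(W,W')]\longrightarrow\Hom(\Phi W,\Phi W'),\qquad[\alpha]\longmapsto\Phi(\alpha),
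\]
kills the $(d+1)$st power of the augmentation ideal of the group algebra of the additive group $\Hom(W,W')$.
\end{definition}

This is the notion of Eilenberg and Mac~Lane \cite{EM}, and it is equivalent to the vanishing of the $(d+1)$st cross effect. Cross effects are exact in $\Phi$. Hence functors of degree at most $d$ are closed under subquotients and extensions. They are also closed under the shift $\Phi\mapsto\Phi(-\oplus V)$, and the degree of a tensor product is at most the sum of the degrees.

Let $\Theta$ be an additive functor and let $j,r\geq1$. Then
\begin{equation}\label{eq:EM}
 W\longmapsto\HH_j(K(\Theta W,r),\Fp)\quad\text{is reduced of degree at most }j.
\end{equation}
Indeed, by the K\"unneth theorem its $(j+1)$st cross effect is the degree $j$ part of a tensor product of $j+1$ reduced homologies of connected spaces.

\begin{lemma}\label{lem:average}
If $\Phi$ has degree less than $f(p-1)$, then for all $\alpha,\beta\colon W\to W'$,
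\[
 \frac1{q-1}\sum_{t\in\Fq^\times}\Phi(\alpha+t\beta)=\Phi(\alpha).
\]
\end{lemma}
\begin{proof}
Let $b_1,\ldots,b_f$ be a basis of $\Fq$ over $\Fp$. In the group algebra we have
\[
 \sum_{t\in\Fq}[\alpha+t\beta]=[\alpha]\prod_{i=1}^f\bigl([b_i\beta]-1\bigr)^{p-1}.
\]
So $\sum_{t\in\Fq}\Phi(\alpha+t\beta)=0$. The formula follows because $q-1=-1$ in $\Fp$.
\end{proof}

\section{Proofs of the theorems and the corollary}
We start with a vanishing result for triangular groups. Let $V_1,\ldots,V_N$ be nonzero finite-dimensional $\Fq$-vector spaces, and put
\[
 W_N=\Fq\oplus V_1\oplus\cdots\oplus V_N.
\]
Let $T_N$ be the group of block upper triangular automorphisms of $W_N$ that are the identity on the first summand and whose other diagonal blocks are scalars.

\begin{proposition}\label{prop:triangular}
\begin{enumerate}
\item $\HH_i(T_N,\Fp)=0$ for $0<i<f(p-1)$.
\item If $\Phi$ is reduced of degree at most $d$, then $\HH_i(T_N,\Phi(W_N))=0$ whenever $i<N$ and $i+d<f(p-1)$.
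\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. Put $V=V_N$. For any $W$, let $\Delta(W)$ be the group of automorphisms
\[
 \begin{pmatrix}1&u\\0&t\end{pmatrix},\qquad u\in\Hom(V,W),\quad t\in\Fq^\times,
\]
of $W\oplus V$. Then $T_N=\Delta(W_{N-1})\rtimes T_{N-1}$.

(1) The group $\HH_j(\Delta(W),\Fp)$ is the space of coinvariants of $\Fq^\times$, acting through the scalars on $W$, on $\HH_j(\Hom(V,W),\Fp)$. For $0<j<f(p-1)$ the averaging operator is zero, by \eqref{eq:EM} and Lemma~\ref{lem:average} with $\alpha=0$ and $\beta=1$. So these groups vanish, and the Lyndon--Hochschild--Serre spectral sequence reduces the claim to $T_{N-1}$.

(2) We may assume that $d<f(p-1)$. A linear map $\varphi\colon W\to W'$ induces a homomorphism $\Delta(W)\to\Delta(W')$, sending $(u,t)$ to $(\varphi u,t)$, for which $\varphi\oplus1$ is equivariant. Hence
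\[
 \Phi_j(W)=\HH_j(\Delta(W),\Phi(W\oplus V))
\]
is a functor of $W$, and there is a spectral sequence
\[
 E^2_{s,j}=\HH_s(T_{N-1},\Phi_j(W_{N-1}))\ \Longrightarrow\ \HH_{s+j}(T_N,\Phi(W_N)).
\]
We claim that $\Phi_0=0$, and that $\Phi_j$ is reduced of degree at most $d+j$ for $j\geq1$. This suffices. If $s+j=i$ and $j\geq1$, then $s<N-1$ and $s+(d+j)<f(p-1)$, so $E^2_{s,j}=0$ by induction.

Let $j\geq1$. Then $\Phi_j(0)=0$, because $\Delta(0)=\Fq^\times$ has order prime to $p$. Since $\Hom(V,W)$ has index prime to $p$ in $\Delta(W)$, the functor $\Phi_j$ is a quotient of
\[
 W\longmapsto\HH_j(\Hom(V,W),\Phi(W\oplus V)).
\]
Let $\mathfrak a$ be the augmentation ideal of $\Fp[\Hom(V,W)]$. The subspaces $\mathfrak a^e\Phi(W\oplus V)$ form subfunctors of $\Phi(-\oplus V)$. They vanish for $e>d$, since $\Phi$ has degree at most $d$ and $u\in\Hom(V,W)$ acts as $\Phi\bigl(1+\left(\begin{smallmatrix}0&u\\0&0\end{smallmatrix}\right)\bigr)$. Each layer $\Psi$ of this filtration has degree at most $d$ and carries the trivial action. Its $j$th homology is therefore $\HH_j(\Hom(V,W),\Fp)\otimes\Psi(W)$, which has degree at most $j+d$. The long exact sequences in homology give the same bound for $\Phi_j$.

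It remains to show that $\Phi_0(W)=0$. Write $\equiv$ for equality in these coinvariants. Let $\iota\colon W\to W\oplus V$ be the inclusion, and put $\rho=1\oplus0\in\End(W\oplus V)$. By Lemma~\ref{lem:average}, the average of the operators $\Phi(1\oplus t)$ is $\Phi(\rho)$. So $x\equiv\Phi(\rho)x$ for every $x\in\Phi(W\oplus V)$. It follows that $\Phi_0(W)$ is spanned by the image of $\Phi(\iota)$, and that
\[
 \Phi(\rho g)x\equiv\Phi(g)x\equiv x\equiv\Phi(\rho)x\qquad(g\in\Delta(W)).
\]
Take $g=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ and $x=\Phi\left(\begin{smallmatrix}\psi\\\lambda\end{smallmatrix}\right)y$, where $y\in\Phi(W)$, $\psi\in\End(W)$ and $\lambda\in\Hom(W,V)$. This gives
\[
 \Phi(\iota(\psi+u\lambda))y\equiv\Phi(\iota\psi)y.
\]
Since $V\neq0$, the identity of $W$ is a sum of maps of the form $u\lambda$. Hence $\Phi(\iota)y$ is congruent to the image of $y$ under the zero map of vector spaces. That image is zero because $\Phi$ is reduced.
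\end{proof}

Let $\rho_i\colon G\to\mathrm{PGL}(V_i)$, for $1\leq i\leq t$, be projective representations on nonzero finite-dimensional $\Fq$-vector spaces. Their \emph{associated extension} $\widehat G$ is the pullback of $\prod_i\mathrm{GL}(V_i)\to\prod_i\mathrm{PGL}(V_i)$ to $G$. It is a central extension of $G$ by $(\Fq^\times)^t$, and it acts linearly on each $V_i$. The next lemma is the basic step of our construction.

\begin{lemma}\label{lem:step}
Assume that $f(p-1)>n$. Let $G$ be a finite group, and let $Y\to BG$ have fibre $K(M,r)$, where $r\geq2$ and $M$ is a finite elementary abelian $p$-group. Let $\widehat G$ be the extension associated with $n$ projective representations of $G$ over $\Fq$. Then there are a group $G_1=U\rtimes\widehat G$, with $U$ a finite $p$-group, and a homotopy commutative square
\[
 \begin{array}{ccc}
 Y'&\longrightarrow&Y\\
 \downarrow&&\downarrow\\
 BG_1&\longrightarrow&BG
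 \end{array}
\]
in which $Y'\to Y$ is $(n,\Fp)$-acyclic and $Y'\to BG_1$ has fibre $K(M',r-1)$ for a finite elementary abelian $p$-group $M'$.
\end{lemma}
\begin{proof}
Form $W_n$ and $T_n$ from the given spaces $V_1,\ldots,V_n$, and let $U\leq T_n$ be the block unitriangular subgroup. The group $\widehat G$ acts block diagonally on $W_n$, trivially on the first summand, and it normalises $U$. So $G_1=U\rtimes\widehat G$ acts on $W_n$ and fixes the vector $w=(1,0,\ldots,0)$. The kernel of $G_1\to G$ is $T_n$.

Embed the $\Fp G$-module $M=\pi_rY$ in a free $\Fp G$-module $I$ of finite rank. The Serre spectral sequence gives an exact sequence
\[
 \HH^r(Y,I)\longrightarrow\Hom_G(M,I)\longrightarrow\HH^{r+1}(G,I)=0.
\]
Choose $c\in\HH^r(Y,I)$ that restricts to the embedding on the fibre. Let $J=I\otimes_{\Fp}W_n$, with the diagonal action of $G_1$. The map $x\mapsto x\otimes w$ is a $G_1$-embedding $I\to J$. Put $Y_1=Y\times_{BG}BG_1$, let $c_1\in\HH^r(Y_1,J)$ be the image of $c$, and define $Y'=Y_1[c_1]$.

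The fibre of $Y'\to BG_1$ is the fibre of the map $K(M,r)\to K(J,r)$ induced by the embedding. This is $K(J/M,r-1)$.

The fibre of $Y_1\to Y$ is $BT_n$. The class $c_1$ vanishes on it, because $c$ is pulled back from $Y$. Hence the fibre of $Y'\to Y$ is $K_{T_n}(J,r-1)$. Since $T_n$ acts trivially on $I$, the mod $p$ homology of this space is the abutment of a spectral sequence with
\[
 E^2_{s,j}=\HH_s\bigl(T_n,\HH_j(K(I\otimes_{\Fp}W_n,r-1),\Fp)\bigr).
\]
These groups vanish for $0<s+j\leq n$. For $j=0$ this is Proposition~\ref{prop:triangular}(1), and for $j\geq1$ it follows from \eqref{eq:EM} and Proposition~\ref{prop:triangular}(2).
\end{proof}

\begin{proposition}\label{prop:oneprime}
Assume that $f(p-1)>n$. Let $Y\to BG$ be a $p$-tower of weight $h$, and let $\widehat G$ be the extension associated with $t\geq nh$ projective representations of $G$ over $\Fq$. Then there are an extension $E$ of $\widehat G$ by a finite $p$-group and an $(n,\Fp)$-acyclic map $BE\to Y$ over $BG$.
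\end{proposition}
\begin{proof}
We use induction on $h$. If $G^*\to G$ is surjective, then the extension associated with the inflated projective representations of $G^*$ is $G^*\times_G\widehat G$. If the lowest stage of the tower has $r_1=1$, then $Y_1=BG^*$ for an extension $G^*$ of $G$ by a $p$-group, and we may replace $G$ by $G^*$. So we may assume that $Y=BG$ or that $r_1\geq2$.

If $Y=BG$, take $E=\widehat G$. This works because the kernel of $\widehat G\to G$ has order prime to $p$.

If $r_1\geq2$, apply Lemma~\ref{lem:step} to $Y_1\to BG$ and the first $n$ projective representations. Pull the rest of the tower back along the resulting map $Y_1'\to Y_1$. We obtain a $p$-tower $Y'\to BG_1$ of weight $h-1$ and an $(n,\Fp)$-acyclic map $Y'\to Y$. The extension of $G_1$ associated with the remaining $t-n$ projective representations maps onto $\widehat G$ with kernel $U$. The induction hypothesis and Lemma~\ref{lem:acyclic} complete the proof.
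\end{proof}

At a single prime one could take all the projective representations to be trivial. However, the resulting factors $\Fq^\times$ would create homology at other primes. To treat all primes at once, we place these factors in the centre of a perfect group and remove the homology of that group in the same process.

\begin{proof}[Proof of Theorem~\ref{thm:KT}]
For each prime $p$, let $q(p)=p^f$ be the least power of $p$ with $f(p-1)>n$ and $p^f\geq7$. We have $q(p)=p$ for all large $p$. So we can choose an integer $b$ such that $q(p)\leq b$ for all primes $p\leq b$, and such that the orders of the homotopy groups of $X$ involve only primes at most $b$.

For $p\leq b$ and $q=q(p)$, let $H_p\leq\SL_{q-1}(\Fq)$ be the group of monomial matrices of determinant one whose underlying permutation is even. It contains all scalar matrices, and its order involves only primes less than $b$. It is also perfect. Indeed, the alternating group of degree $q-1$ is perfect, and a diagonal matrix with entries $a,a^{-1},1,\ldots,1$ in any order is the commutator of another such matrix with a $3$-cycle. Put $H=\prod_{p\leq b}H_p$.

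Let $\Pi=\pi_1X$, and let $X_p\to B\Pi$ be the fibrewise localisation of $X\to B\Pi$ at $p$; see \cite{BK}. Its higher homotopy groups are the $p$-parts of those of $X$. Hence $X$ is the fibre product over $B\Pi$ of the spaces $X_p$ with $p\leq b$. Each $X_p\to B\Pi$ is a $p$-tower, say of weight $h_p$.

For $p\leq b$, let $\overline H_p$ be the quotient of $H$ by the scalar matrices of the factor $H_p$. This is a perfect group. It has a projective representation over $\mathbb F_{q(p)}$ whose associated extension is $H$. By Lemma~\ref{lem:plus} there is a $p$-tower $A_p\to B\overline H_p$, say of weight $h_p'$, with $A_p$ an $(n,\Fp)$-acyclic space. Taking $t$th powers stage by stage does not change the weight of a tower. Therefore, for every $t\geq1$,
\[
 X_p\times A_p^{\,t}\longrightarrow B\bigl(\Pi\times\overline H_p^{\,t}\bigr)
\]
is a $p$-tower of weight $h_p+h_p'$, and this number does not depend on $t$. Fix $t\geq1$ with $t\geq n(h_p+h_p')$ for all $p\leq b$.

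The $t$ factors $\overline H_p$ give $t$ projective representations of $\Pi\times\overline H_p^{\,t}$. Their associated extension is $\Gamma=\Pi\times H^t$, which is the same group for every $p$. Proposition~\ref{prop:oneprime} provides an extension $G_p$ of $\Gamma$ by a finite $p$-group and an $(n,\Fp)$-acyclic map $BG_p\to X_p\times A_p^{\,t}$. Since $A_p^{\,t}$ is $(n,\Fp)$-acyclic, projection gives an $(n,\Fp)$-acyclic map $BG_p\to X_p$ over $B\Pi$.

Let $G$ be the fibre product over $\Gamma$ of the groups $G_p$ with $p\leq b$. The composites $BG\to BG_p\to X_p$ define a map $BG\to X$ over $B\Pi$. As $G\to\Pi$ is surjective, the fibre $F$ of this map is $\pi$-finite. Its homotopy groups involve only primes at most $b$, so $\widetilde\HH_*(F,\Fp)=0$ for $p>b$.

Let $p\leq b$. The kernel of $G\to G_p$ has order prime to $p$, so the fibre $F_p$ of $BG\to X_p$ is $(n,\Fp)$-acyclic. There is a fibration $F\to F_p\to Z_p$, where $Z_p$ is the fibre of $X\to X_p$. The space $Z_p$ is simply connected, and its homotopy groups have order prime to $p$. Hence $\HH_*(F,\Fp)\cong\HH_*(F_p,\Fp)$.

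Thus $F$ is $(n,\Fp)$-acyclic for every prime $p$. Its integral homology groups are finitely generated, so it is $(n,\Z)$-acyclic. The last assertion of the theorem is Lemma~\ref{lem:acyclic}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:acyclic}]
Apply Theorem~\ref{thm:KT} to the space $A$ given by Lemma~\ref{lem:plus} with $R=\Z$.
\end{proof}

Before turning to the main theorem, we prove the extension of \eqref{eq:CM} to lattices.

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $e\in\OO G$ be a primitive idempotent with $eS\neq0$. As $S$ is absolutely simple, $eL'$ has rank one for every lift $L'$ of $S$. So the character $\psi$ of $L'$ restricts to an algebra homomorphism $e\OO Ge\to\OO$. If $\chi$ is the only character of a lift, then $1=\chi(e)\in\eta(L)$ and there is nothing to prove. Assume that there are others.

Take a resolution $P_\bullet\to L$ by finitely generated projective modules, and write $P_j=(\OO Ge)^{b_j}\oplus P_j'$ with $\Hom(P_j',S)=0$. For every lift $L'$ we then have $\Hom(P_j',L')=0$. Hence the complex $\Hom_{\OO G}(P_\bullet,L')$ has terms $\OO^{b_j}$ and differentials
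\[
 \psi(D_j)\colon\OO^{b_{j-1}}\to\OO^{b_j},
\]
where the $D_j$ are matrices over $e\OO Ge$ that do not depend on $L'$. Over the field of fractions, the cohomology of this complex lies in degree zero and has dimension $\delta_{\chi\psi}$. Therefore
\[
 \rank\psi(D_1)=b_0-\delta_{\chi\psi},\qquad\rank\psi(D_{j+1})=b_j-\rank\psi(D_j).
\]
If $s=\rank\chi(D_{2m})$, it follows that $\rank\psi(D_{2m})=s-1$ for all $\psi\neq\chi$.

Let $x\in e\OO Ge$ be the determinant of an $s\times s$ submatrix of $D_{2m}$, expanded with the factors in any order. For each $\psi$, the value $\psi(x)$ is the corresponding minor of $\psi(D_{2m})$. It vanishes for $\psi\neq\chi$, so $\chi(x)\in\eta(L)$. The module $\Ext^{2m}_{\OO G}(L,L)$ is the torsion submodule of $\coker\chi(D_{2m})$. By the Smith normal form, its length is the colength of the ideal generated by these minors $\chi(x)$. This proves the inequality.

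All lifts have the same character modulo $\mathfrak m$. So the existence of some $\psi\neq\chi$ gives $\eta(L)\subseteq\mathfrak m$, and hence $\Ext^{2m}_{\OO G}(L,L)\neq0$ for all $m\geq1$. The exact sequences
\[
 0\to\Ext^i_{\OO G}(L,L)\otimes_\OO k\to\Ext^i_{kG}(S,S)\to\Ext^{i+1}_{\OO G}(L,L)[\mathfrak m]\to0
\]
now give the second assertion.
\end{proof}

Suppose that $\OO$ contains the $|G|$th roots of unity and that $S=k$. The lifts of $S$ are then the characters of the largest abelian $p$-quotient $P$ of $G$. An element of $\OO P$ that is killed by all nontrivial characters is a multiple of $\sum_{g\in P}g$. So $\eta(\OO)=|P|\OO$, and we recover the $p$-part of \eqref{eq:CM}.

For the converse of \eqref{eq:CM} we need suitable elements of $\Z Q$. Let $\varepsilon\colon\Z Q\to\Z$ be the augmentation, and let $\sigma(Q)$ be the sum of the elements of $Q$.

\begin{lemma}\label{lem:diagonal}
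Let $Q$ and $A$ be finite abelian groups such that $|Q|$ divides $|A|$. There are $d_1,\ldots,d_l\in\Z Q$ with $\bigoplus_i\Z/\varepsilon(d_i)\Z\cong A$ such that every nontrivial character of $Q$ vanishes on exactly one $d_i$.
\end{lemma}
\begin{proof}
Write $A=\bigoplus_{i=1}^l\Z/a_i\Z$ with $a_i\geq1$, and write $|Q|=t_1\cdots t_l$ with $t_i\mid a_i$. Choose subgroups $1=Q_0\leq\cdots\leq Q_l=Q$ with $[Q_i:Q_{i-1}]=t_i$. Let $\nu_i$ be the sum of a transversal of $Q_{i-1}$ in $Q_i$, and put
\[
 d_i=\frac{a_i}{t_i}\,\nu_i+(a_i+1)\bigl(|Q_{i-1}|-\sigma(Q_{i-1})\bigr).
\]
If a character $\chi$ is trivial on $Q_i$, then $\chi(d_i)=a_i$. If it is trivial on $Q_{i-1}$ but not on $Q_i$, then $\chi(d_i)=0$. If it is nontrivial on $Q_{i-1}$, then $|\chi(d_i)|\geq(a_i+1)-a_i>0$. For $\chi\neq1$ the second case occurs for exactly one $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
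The implication from (1) to (2) is \eqref{eq:CM}. Assume (2), and put $A_i=Q$ for even $i>n$. Let $\mathfrak I$ be the augmentation ideal of $\Q Q$. We construct finite complexes $X_1\subseteq X_2\subseteq\cdots$ with fundamental group $Q$ such that
\begin{enumerate}
\item[(a)] $\widetilde\HH_*(\widetilde X_m,\Q)$ is concentrated in degree $2m$, where it is isomorphic to $\mathfrak I$;
\item[(b)] $\HH_2(X_m,\Z)\cong\Lambda^2Q$ and $\HH_{2j-1}(X_m,\Z)\cong A_{2j}$ for $2\leq j\leq m$, and all other integral homology groups of $X_m$ in degrees at least $2$ vanish.
\end{enumerate}

Let $X_0$ be a finite connected $2$-complex with fundamental group $Q$, and let $s$ be the rank of $\HH_2(X_0,\Z)$. The Euler characteristic of $X_0$ is $s+1$, so $\pi_2X_0\otimes\Q\cong\mathfrak I\oplus(\Q Q)^s$. By Hopf's theorem, the Hurewicz map $\pi_2X_0\to\HH_2(X_0,\Z)$ has the finite cokernel $\HH_2(Q,\Z)\cong\Lambda^2Q$. Choose $x_1,\ldots,x_s\in\pi_2X_0$ that map to a basis of its image, and choose $y_1,\ldots,y_s\in\pi_2X_0$ that are linearly independent over $\Q Q$. For a large integer $\lambda$, the elements
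\[
 x_i+\lambda\bigl(|Q|-\sigma(Q)\bigr)y_i\qquad(1\leq i\leq s)
\]
are linearly independent at every character of $Q$, and hence over $\Q Q$. They have the same Hurewicz images as the $x_i$. Attaching $3$-cells along them gives a complex $X_1$ that satisfies (a) and (b).

Suppose that $X_m$ has been constructed. Apply Lemma~\ref{lem:diagonal} to $A_{2m+2}$, and let $D$ be the endomorphism $\operatorname{diag}(d_1,\ldots,d_l)$ of $(\Z Q)^l$. Both $\ker D$ and $\coker D$ become isomorphic to $\mathfrak I$ after tensoring with $\Q$. So does $\pi_{2m}X_m$, by (a) and the rational Hurewicz theorem. Clearing denominators gives a $\Z Q$-homomorphism
\[
 \alpha\colon\coker D\longrightarrow\pi_{2m}X_m
\]
that is a rational isomorphism. After multiplying $\alpha$ by the order of $\HH_{2m}(X_m,\Z)$, we may assume that its image maps to zero in that group.

Attach $(2m+1)$-cells $e_1,\ldots,e_l$ along the images under $\alpha$ of the standard generators, and call the result $X'$. The module $\pi_{2m+1}(X',X_m)$ is free over $\Z Q$ on the $e_i$. Each $d_ie_i$ has zero boundary in $\pi_{2m}X_m$, so it lifts to $\pi_{2m+1}X'$. Attach $(2m+2)$-cells along such lifts to obtain $X_{m+1}$.

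The cellular chain complex of $(\widetilde X_{m+1},\widetilde X_m)$ is the map $D$, placed in degrees $2m+2$ and $2m+1$. The boundary map $\coker D\to\HH_{2m}(\widetilde X_m,\Z)$ is a rational isomorphism, and (a) follows for $X_{m+1}$. The chain complex of $(X_{m+1},X_m)$ is the map $\varepsilon(D)$, which is injective with cokernel $A_{2m+2}$. The boundary map from this cokernel to $\HH_{2m}(X_m,\Z)$ is zero by the choice of $\alpha$, and (b) follows.

Let $Z$ be the wedge of $\bigcup_mX_m$ with finite simply connected Moore complexes having $A_i$ as homology in degree $i-1$, for the odd $i$ with $3\leq i\leq n$. The universal cover of $Z$ has finite skeleta and is rationally acyclic. So all homotopy groups of $Z$ are finite. Theorem~\ref{thm:KT}, applied to the $(n+1)$st Postnikov section of $Z$, gives a finite group $G$ with $\HH_i(G,\Z)\cong\HH_i(Z,\Z)$ for $i\leq n$. Since $G/G'\cong\HH_1(G,\Z)$ and $\HH^i(G,\Z)\cong\HH_{i-1}(G,\Z)$ for $i\geq2$, this group has all the required properties.
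\end{proof}

For the counterexamples to Conjecture~S we kill cohomology with chosen simple coefficients. Let $\Pi$ be a finite group and let $\mathcal S$ be a set of simple $\Fp\Pi$-modules. Call a finitely generated module over the $p$-adic group ring $\Z_p\Pi$ \emph{admissible} if all its simple subquotients lie in $\mathcal S$. Equivalently, it is annihilated by an idempotent that annihilates exactly the simple modules in $\mathcal S$. Hence admissible modules are closed under subquotients and extensions, and every finitely generated module has a largest admissible quotient.

\begin{lemma}\label{lem:kill}
Assume that $\Pi$ acts trivially on every admissible lattice. Let $Y$ be $\pi$-finite with $\pi_1Y=\Pi$, and let $r\geq2$ satisfy $\HH^r(Y,\Fp)=0$. Then there is a $\pi$-finite space $Y'$ with $\pi_1Y'=\Pi$ such that, for all $E\in\mathcal S$,
\[
 \HH^i(Y',E)\cong\HH^i(Y,E)\quad(i\leq r),\qquad\HH^{r+1}(Y',E)=0.
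\]
\end{lemma}
\begin{proof}
Let $C$ be a minimal complex of finitely generated projective $\Z_p\Pi$-modules that is homotopy equivalent to the chain complex of $\widetilde Y$ with coefficients in $\Z_p$. Then $\HH^i(Y,E)=\Hom(C_i,E)$ for every simple module $E$. Put $\overline C=\coker(C_{r+2}\to C_{r+1})$, and let $M$ be its largest admissible quotient.

We claim that $M$ is finite. Otherwise its torsion-free quotient is a nonzero admissible lattice, so the trivial module occurs in $\overline C\otimes\Q$. Since $\HH_{r+1}(C)$ is finite, $\overline C\otimes\Q$ embeds in $C_r\otimes\Q$. Thus $\Hom(C_r,\Z_p)\neq0$, which contradicts $\HH^r(Y,\Fp)=0$.

The projection $C_{r+1}\to M$ defines a class $\kappa\in\HH^{r+1}(Y,M)$. Put $Y'=Y[\kappa]$, and regard $Y'\to Y$ as an inclusion. Its fibre is $K(M,r)$. The space $\widetilde Y$ is simply connected and $\HH_{r+1}(K(M,r),\Z)=0$. So the Serre spectral sequence shows that $\HH_i(\widetilde Y,\widetilde Y';\Z_p)$ is $M$ for $i=r+1$ and is zero for all other $i\leq r+2$. Consequently $\HH^i(Y,Y';E)=0$ for $i\leq r$, and there is an exact sequence
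\begin{multline*}
 0\to\HH^r(Y,E)\to\HH^r(Y',E)\to\Hom_{\Z_p\Pi}(M,E)\xrightarrow{\ a\ }\HH^{r+1}(Y,E)\\
 \to\HH^{r+1}(Y',E)\to\Ext^1_{\Z_p\Pi}(M,E)\xrightarrow{\ b\ }\HH^{r+2}(Y,E).
\end{multline*}
Up to sign, $a$ and $b$ are Yoneda multiplication with $\kappa$.

Let $E\in\mathcal S$. The map $a$ is bijective, because $\Hom(M,E)=\Hom(\overline C,E)=\Hom(C_{r+1},E)$. Suppose that an extension $0\to E\to\widehat M\to M\to0$ lies in the kernel of $b$. Then $\kappa$ lifts to $\HH^{r+1}(Y,\widehat M)$. Coboundaries lift because $C_r$ is projective, so the projection $\overline C\to M$ lifts to $\widehat M$. As $\widehat M$ is admissible, this lift factors through $M$, and the extension splits. So $b$ is injective, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:S}]
(1) Let $N$ be the largest quotient of the projective cover of $S$ all of whose composition factors are $S$. Maximality gives $\Ext^1_{KG}(N,S)=0$. Choose a simple submodule $S\subseteq N$. Then $\Ext^1_{KG}(S,S)$ embeds in $\Ext^2_{KG}(N/S,S)$, so the latter group is nonzero. All composition factors of $N/S$ are $S$, and hence $\Ext^2_{KG}(S,S)\neq0$.

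(2) Choose $q=p^f$ with $q>8f^2+1$, and let $R=\Fq[x]/(x^2)$. The group $\SL_2(R)$ is generated by elementary matrices. Each of them is a commutator of an elementary matrix with a diagonal matrix from $\SL_2(\Fq)$. So $\SL_2(R)$ is perfect and is the normal closure of $\SL_2(\Fq)$. Let $\Pi$ be its universal central extension. Then $\HH^2(\Pi,\Fp)=0$.

Since $q>9$, the group $\SL_2(\Fq)$ is perfect with trivial Schur multiplier \cite{Ste}, so it lifts to a subgroup of $\Pi$. The normal closure of this subgroup is $\Pi$, because the quotient by it is both perfect and abelian.

Regard $S_0=\Fq^2$ as an $\Fp\Pi$-module, and let $\mathcal S$ be the set of composition factors of $\End_{\Fp}(S_0)$. It contains the trivial module. We check that $\Pi$ acts trivially on every admissible lattice $L$.

Let $T$ and $U$ be the diagonal and the upper unitriangular subgroups of $\SL_2(\Fq)$. The order of $T$ is prime to $p$, and $\End_{\Fp}(S_0)$ has dimension $4f^2$. So at most $4f^2$ distinct characters of $T$ occur in $L\otimes\overline\Q_p$. Suppose that a nontrivial character of $U$ occurs there. Its stabiliser in $T$ is $\{\pm1\}$, so the restriction to $T$ contains a nonzero representation induced from $\{\pm1\}$. Such a representation contains at least $(q-1)/2>4f^2$ distinct characters, a contradiction. Hence $U$ acts trivially on $L$, and so does its normal closure $\Pi$.

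Starting from $B\Pi$, apply Lemma~\ref{lem:kill} for $r=2,\ldots,n-1$ in turn. The hypothesis $\HH^r(Y,\Fp)=0$ holds at each step, because $\HH^2(\Pi,\Fp)=0$ and $\Fp\in\mathcal S$. We obtain a $\pi$-finite space $Y$ with $\pi_1Y=\Pi$ and $\HH^i(Y,E)=0$ for all $E\in\mathcal S$ and $3\leq i\leq n$. Theorem~\ref{thm:KT} gives a finite group $G$, mapping onto $\Pi$, such that
\[
 \Ext^i_{\Fp G}(S_0,S_0)\cong\HH^i(G,\End_{\Fp}(S_0))\cong\HH^i(Y,\End_{\Fp}(S_0))=0\qquad(3\leq i\leq n).
\]

Now let $K$ be any field of characteristic $p$, and let $K_1$ be one of the fields in the product decomposition of $K\otimes_{\Fp}\Fq$. The image of $\Fp G$ in $\End_{\Fp}(S_0)$ is the full matrix ring $M_2(\Fq)$. Hence $S=K_1^2$ is a simple $KG$-module and a direct summand of $K\otimes_{\Fp}S_0$. It follows that $\Ext^i_{KG}(S,S)=0$ for $3\leq i\leq n$. Finally, $(K_1[x]/(x^2))^2$ is an extension of $S$ by $S$. It does not split, since the kernel of $\SL_2(R)\to\SL_2(\Fq)$ acts nontrivially on it.
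\end{proof}

Degree three is exceptional in Theorem~\ref{thm:main} for a reason. Let $d\geq1$ be the $p$-rank of $G/G'$, and let $P$ be the largest $p$-quotient of $G$. Inflation embeds $\HH^2(P,\Fp)$ in $\HH^2(G,\Fp)$, and the Golod--Shafarevich inequality \cite{Roq} gives $\dim\HH^2(P,\Fp)>d^2/4$. So the $p$-rank of $\HH^3(G,\Z)$ exceeds $d^2/4-d$, and this group cannot be prescribed freely. We have not settled the following question.

\begin{question}
Given a noncyclic finite abelian group $Q$, which groups occur as $\HH^3(G,\Z)$ for finite groups $G$ with $G/G'\cong Q$, besides those having $\Lambda^2Q$ as a direct summand?
\end{question}

\section*{Statement on the use of AI}
This article, including its proofs, was produced by an AI system. No computer calculations enter the arguments.

\end{document}
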